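\documentclass[11pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\F}{\mathcal{F}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defi}[thm]{Definition}
\newtheorem{question}[thm]{Question}

\newcommand{\vs}{\vspace{0.3cm}}


\begin{document}

\title{Hyperbolicity and smooth actions on compact manifolds:\\
Higman's group and its relatives}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\vspace{-1cm}

\noindent{\bf Abstract:} We show that every action of Higman's group by $C^{1+\alpha}$
diffeomorphisms of a compact manifold, of any dimension, is trivial. No invariant measure
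is assumed. This follows from a dynamical statement about two consecutive Baumslag-Solitar
relations: if $cac^{-1}=a^2$, $aba^{-1}=b^2$ and $b$ has infinite order, then the derivatives
of the iterates of $c$ or $c^{-1}$ grow exponentially. We also deduce that neither the
Baumslag-Gersten one-relator group nor a certain finitely-generated, torsion-free, solvable
group acts faithfully by $C^{1+\alpha}$ diffeomorphisms on any compact manifold. All these
groups act faithfully by bi-Lipschitz homeomorphisms on every manifold.

\section{Introduction}

\subsection{General panorama}

Deciding whether a given finitely-generated group acts smoothly on some compact manifold
is a basic problem in and around the Zimmer program. The standard obstructions that are valid in
arbitrary dimension come from large finite subgroups, or from property (T) and its
strengthenings. See \cite{FS} for groups with no action, or no volume-preserving action,
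in any dimension; \cite{BFH} for higher-rank lattices; and \cite{LM} for measure-preserving
actions of Kazhdan groups. Lattices are also the source of rigidity in the recent construction
of groups of prescribed critical regularity on spheres \cite{EN}.

In dimension 1, a much more elementary mechanism is available. Bonatti, Monteverde, Navas
and Rivas \cite{BMNR} proved that in every faithful, orientation-preserving $C^1$ action of
$$BS(1,n) := \big\langle a,b \mid aba^{-1}=b^n \big\rangle, \qquad n \geq 2,$$
on the closed interval, the element $a$ has a fixed point with derivative $n$. Thus, the
hyperbolicity of the relation forces hyperbolicity of the dynamics. In higher dimension,
there are results of this type for actions close to the trivial one \cite{BKKT,McC}, and
there are results on surfaces \cite{AGX,GL}.

The natural test for such a mechanism is Higman's group \cite{Hig}
$$H_4 := \big\langle a_i \ (i \in \Z/4\Z) \mid a_i a_{i+1} a_i^{-1} = a_{i+1}^2 \big\rangle .$$
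This group is infinite and torsion-free, and it has neither nontrivial finite quotients nor
nontrivial finite-dimensional representations. Since it is built from copies of $BS(1,2)$ by
amalgamation, it has no nontrivial Kazhdan subgroup, so the obstructions of the first
paragraph say nothing about it. Rivas and Triestino \cite{RT} showed that $H_4$ acts faithfully
by homeomorphisms on the line, hence on every manifold. Using \cite{BMNR}, they also showed that
its $C^1$ actions on the line and the circle are trivial. In higher dimension, they observed that
Thurston's stability theorem \cite{Thu} rules out nontrivial $C^1$ actions {\em having a finite
orbit}. To our knowledge, the following was open in each dimension $\geq 2$, even for
$C^\infty$ actions.

\begin{question} \label{q:main}
Does Higman's group admit a nontrivial smooth action on a compact manifold?
\end{question}

We answer this in the negative, by making the arguments of \cite{BMNR} work in the absence
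of a fixed point.

Throughout, $M$ is a compact, connected, smooth manifold of dimension $d \geq 1$, possibly
with boundary, and $0 < \alpha \leq 1$. Diffeomorphisms need not preserve orientation.

\subsection{Statements of results}

The answer to Question \ref{q:main} is given by the next

\begin{thm} \label{t:higman}
Every homomorphism from $H_4$ into $\Diff^{1+\alpha}(M)$ is trivial.
\end{thm}

To state the dynamical result behind it, we fix a smooth embedding $M \subset \R^D$ and endow
$M$ with the induced Riemannian metric. For $f \in \Diff^1(M)$ and $x \in M$, we let
$$\rho(f,x) := \log \max \big\{ \|Df(x)\|, \|Df(x)^{-1}\| \big\} \geq 0,
\qquad \rho(f) := \max_{x \in M} \rho(f,x).$$
Notice that
\begin{equation} \label{e:cocycle}
\rho(fg,x) \leq \rho \big( f,g(x) \big) + \rho(g,x)
\quad \mbox{ and } \quad \rho \big( f^{-1},f(x) \big) = \rho(f,x).
\end{equation}
In particular, $\rho(f^k)/k$ converges as $k \to \infty$. We say that $f$ has {\em subexponential
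growth} if the limit is zero. (This amounts to the vanishing of all Lyapunov exponents of all
invariant probability measures of $f$.) Our main result is

\begin{thm} \label{t:main}
Let $a,b,c$ in $\Diff^{1+\alpha}(M)$ satisfy $cac^{-1} = a^{n'}$ and $aba^{-1} = b^n$ for certain
integers $n,n' \geq 2$. If $c$ has subexponential growth, then $b$ has finite order.
\end{thm}

Let $\|f\|$ denote the $C^{1+\alpha}$ size of $f$ and its inverse (see \S \ref{s:holder} for a formula).
We say that $f \in \Diff^{1+\alpha}(M)$ is {\em slow} if $\|f^k\| = k^{o(1)}$ as $k \to \infty$.
Theorem \ref{t:main} follows by applying the first of the next two propositions to the
pair $(c,a)$, and the second to the pair $(a,b)$.

\begin{prop} \label{p:slow}
Let $a,b$ in $\Diff^1(M)$ satisfy $aba^{-1}=b^n$, with $n \geq 2$. If $a$ has subexponential
growth, then $\rho(b^k) = o(\log k)$. If, in addition, $a$ and $b$ are of class $C^{1+\alpha}$, then
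$b$ is slow.
\end{prop}

\begin{prop} \label{p:finite}
Let $a,b$ in $\Diff^{1+\alpha}(M)$ satisfy $aba^{-1}=b^n$, with $n \geq 2$. If $a$ is slow, then $b$
has finite order.
\end{prop}

Each proposition develops an argument of \cite{BMNR}. For the first, we expand $t$ in base
$n$, so that the maps $b^t$ become exponentially many short words whose derivatives can be
controlled. This is how multipliers are computed in \cite[\S 4.3]{BMNR}, and it goes back to
Cantwell and Conlon \cite{CC}. On the interval, the control comes from a parabolic endpoint. Here it
comes from invariant measures, and at first it only holds for many $t$ at a well-chosen point. We pass to all
$t$ and all points by combining the finite dimension of $M$ with concentration of measure
on the set of digits, in the spirit of \cite{GM}.

For the second proposition, we use the central idea of \cite[\S 4.1]{BMNR}, which stems from
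\cite{Bon,Thu}: maps close to the identity compose like translations, so conjugating by $a$
multiplies a small displacement by almost $n$, and this cannot go on forever. We have no
fixed point near which the maps are close to the identity. Instead, at an arbitrary point, we find a power
$a^m$ that is close to the identity by the pigeonhole principle. (Slow growth is exploited
similarly in \cite{HKR}.) The main step is to show that the commutator $[a^m,b]$ then {\em remains}
close to the identity after many more than $m$ conjugations by $a$. A comparison of scales, modeled on the
periodicity theorems of Morse-Hedlund \cite{MH} and Fine-Wilf \cite{FW}, shows that it does so forever.

\subsection{Some consequences and comments}

We first record what Theorem \ref{t:main} says about chains of relations.

\begin{cor} \label{c:chain}
{\em (i)} If $a_0,\ldots,a_3$ in $\Diff^{1+\alpha}(M)$ satisfy $a_i a_{i+1} a_i^{-1} = a_{i+1}^{n_i}$, with
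$n_i \geq 2$, for $i=0,1,2$, then $a_3$ has finite order.

\noindent {\em (ii)} If a sequence $(a_i)_{i \in \Z}$ in $\Diff^{1+\alpha}(M)$ satisfies
$a_i a_{i+1} a_i^{-1} = a_{i+1}^{2}$ for all $i$, then each $a_i$ is the identity.
\end{cor}

\noindent{\em Proof:} In (i), we have
$\rho \big( a_1^{n_0^k} \big) = \rho(a_0^k a_1 a_0^{-k}) \leq \rho(a_1) + 2k\rho(a_0)$. Hence $a_1$ has
subexponential growth, and Theorem \ref{t:main} applies to $(c,a,b) = (a_1,a_2,a_3)$.

In (ii), all the $a_i$'s have finite order by (i), and we conclude by Higman's argument \cite{Hig}.
Suppose they are not all trivial, and let $p$ be the smallest prime dividing the order of one
of them, say $a_{i+1}$. If $q$ is the order of $a_i$, then $a_{i+1}^{2^q} = a_{i+1}$, hence $p$ divides $2^q-1$.
The multiplicative order of $2$ modulo $p$ is larger than 1 and divides both $q$ and $p-1$. Thus $q$ has a prime
factor smaller than $p$, a contradiction. $\hfill\square$

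\vs

Theorem \ref{t:higman} is the case of (ii) where the sequence has period 4. Other periods give the same
conclusion for the Higman groups with more generators. Next, consider the Baumslag-Gersten group \cite{Bau}
$$BG := \big\langle b,h \mid (hbh^{-1})\, b\, (hbh^{-1})^{-1} = b^2 \big\rangle ,$$
which is a torsion-free, one-relator group.

\begin{thm} \label{t:BG}
Every homomorphism from $BG$ into $\Diff^{1+\alpha}(M)$ sends $b$ to the identity, hence has cyclic image.
\end{thm}

\noindent{\em Proof:} Apply Corollary \ref{c:chain} (ii) to the images of $a_i := h^{-i} b h^{i}$. $\hfill\square$

\vs

The obstruction is already visible in solvable groups. We are not aware of an earlier torsion-free, amenable
group with the property below.

\begin{thm} \label{t:solvable}
There is a 4-generated, torsion-free, solvable group, of derived length at most 4, that has no faithful action by
$C^{1+\alpha}$ diffeomorphisms on any compact manifold, for any $\alpha > 0$.
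\end{thm}

\noindent{\em Proof:} Start with $\Gamma_0 := \langle a_0 \rangle \simeq \Z$. Given $\Gamma_i$ and an element
$a_i \in \Gamma_i$ of infinite order, let $a_i$ act on $\Z[1/2]$ by multiplication by 2, and consider the induced module
$$V_i := \Z[\Gamma_i] \otimes_{\Z[\langle a_i \rangle]} \Z[1/2].$$
As a group, $V_i$ is a direct sum of copies of $\Z[1/2]$. As a module, it is generated by
$a_{i+1} := 1 \otimes 1$. Hence $\Gamma_{i+1} := \Gamma_i \ltimes V_i$ is generated by $\Gamma_i$ and $a_{i+1}$, and
$a_i a_{i+1} a_i^{-1} = a_{i+1}^2$ holds in it. The group $\Gamma_3$ is generated by $a_0,\ldots,a_3$ and has a normal
series with four torsion-free Abelian factors. By Corollary \ref{c:chain} (i), in each $C^{1+\alpha}$ action of $\Gamma_3$,
a nontrivial power of $a_3$ acts trivially. $\hfill\square$

\begin{rem}
Connectedness of $M$ is irrelevant in Theorem \ref{t:main}, hence in all its consequences. Indeed, suitable powers
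of $a,b,c$ preserve each component and satisfy relations of the same form.
\end{rem}

\begin{rem}
Differentiability cannot be dropped. The three groups above are left-orderable: this is proved in \cite{RT}
for $H_4$, it follows from local indicability \cite{How} for $BG$, and it is clear for $\Gamma_3$. Thus they
act faithfully on $[0,1]$, and by \cite{DKN} these actions can be taken bi-Lipschitz. Letting them act on the first
factor of an embedded shell $[0,1] \times S^{d-1}$, we get faithful bi-Lipschitz actions on every manifold.
\end{rem}

\begin{rem}
Two questions are not settled here. The first is whether Theorem \ref{t:higman} holds in class $C^1$ for
$d \geq 2$: our proof of Proposition \ref{p:finite} needs the H\"older condition. The second is whether
subexponential growth of $a$ suffices in Proposition \ref{p:finite}, as it does on the interval by \cite{BMNR}.
\end{rem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

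\section{On the growth of the distorted element}

In this section, we prove Proposition \ref{p:slow}. Thus, $a$ and $b$ are $C^1$ diffeomorphisms
such that $aba^{-1}=b^n$ and $\rho(a^k) = o(k)$. They generate a solvable (hence amenable) group $G$.
We denote by $\dist$ the Riemannian distance on $M$.

We identify $I_\ell := \{0,1,\ldots,n^\ell-1\}$ with $\{0,\ldots,n-1\}^\ell$ by writing
$t = \sum_{i<\ell} t_i n^i$. For a digit $\tau \in \{0,\ldots,n-1\}$, we let $g_\tau := a^{-1}b^\tau$.
For $t \in I_\ell$ and $0 \leq i \leq j \leq \ell$, we let
\begin{equation} \label{e:words}
w_{i,j} = w_{i,j}(t) := g_{t_{j-1}} \cdots g_{t_i}
= a^{-(j-i)} \, b^{\, t_i + t_{i+1}n + \cdots + t_{j-1}n^{j-1-i}}.
\end{equation}
In particular, $b^t = a^\ell \, w_{0,\ell}(t)$.

\subsection{Typical words have small derivatives}

For $L \geq 1$, consider the continuous function
$$F_L(x) := \frac{1}{n^L} \sum_{t \in I_L} \rho \big( a^{-L}b^t, x \big).$$

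\begin{lem} \label{l:exponents}
For each $\varepsilon > 0$, there exists $L \geq 1$ such that $\int F_L \, d\mu < \varepsilon L$ for every
$G$-invariant probability measure $\mu$ on $M$.
\end{lem}

\noindent{\em Proof:} We first fix $\mu$ and show that $\int F_L \, d\mu = o(L)$, using the classical
reduction to triangular matrices. Let $\hat{M}$ be the compact bundle of complete flags in the tangent
spaces of $M$. By amenability, $\mu$ lifts to a $G$-invariant probability measure $\hat\mu$ on $\hat M$. For $g \in G$,
$1 \leq j \leq d$, and a flag $\hat x = (V_0 \subset \cdots \subset V_d)$, let $\chi_j(g,\hat x)$ be the logarithm of the norm
of the map induced by $Dg$ on the line $V_j/V_{j-1}$. Then
$$\chi_j(gh,\hat x) = \chi_j \big( g,h(\hat x) \big) + \chi_j(h,\hat x)
\quad \mbox{ and } \quad |\chi_j(g,\hat x)| \leq \rho(g).$$
Hence, for every $G$-invariant measurable set $Y \subset \hat M$, the map
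$g \mapsto \int_Y \chi_j(g,\cdot) \, d\hat\mu$ is a homomorphism from $G$ into $\R$. It vanishes at $b$ because $b$
is conjugate to $b^n$, and at $a$ because $\rho(a^k) = o(k)$. Therefore, it is zero.

Endow $\Omega := \{0,\ldots,n-1\}^{\N}$ with the uniform product measure, and consider the measure-preserving
transformation of $\Omega \times \hat M$ given by
$T(\omega,\hat x) := \big( \mathrm{shift}(\omega), g_{\omega_0}(\hat x) \big)$. By the random ergodic theorem
\cite{Kak}, up to null sets, each $T$-invariant set has the form $\Omega \times Y$, with $Y$ invariant under all the
$g_\tau$'s.\footnote{Here is the argument. Let $\phi \in L^2$ be $T$-invariant, and let
$\bar\phi(\hat x) := \int \phi(\omega,\hat x) \, d\omega$. The conditional expectation of $\phi$ given
$\hat x,\omega_0,\ldots,\omega_{L-1}$ is $\bar\phi(g_{\omega_{L-1}} \cdots g_{\omega_0}(\hat x))$. It has the same norm as
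$\bar\phi$ and converges to $\phi$. As $\bar\phi$ is an orthogonal projection of $\phi$, we get $\phi = \bar\phi$.}
These maps generate $G$. Thus, Birkhoff's theorem and the previous paragraph show that, for almost every
$(\omega,\hat x)$ and all $j$,
\begin{equation} \label{e:birkhoff}
\chi_j \big( g_{\omega_{L-1}} \cdots g_{\omega_0}, \hat x \big) = o(L).
\end{equation}

Fix such a pair, with $\hat x$ based at $x$. In orthonormal bases adapted to the successive flags, the derivative of
$g_{\omega_{L-1}} \cdots g_{\omega_0}$ at $x$ is a product of $L$ upper-triangular matrices with uniformly bounded entries.
By (\ref{e:birkhoff}), the product of the $j^{th}$ diagonal entries of any run of consecutive factors has modulus $e^{o(L)}$,
uniformly over the runs. Each entry of the full product is a sum of at most $(L+1)^d$ terms, and each term is a
product of at most $d$ such runs and at most $d-1$ off-diagonal entries. Hence the norm of the product is at most
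$e^{o(L)}$. Its determinant has modulus $e^{o(L)}$, so the same bound holds for its inverse. Thus
$\rho(g_{\omega_{L-1}} \cdots g_{\omega_0},x) = o(L)$ almost surely, and dominated convergence yields $\int F_L \, d\mu = o(L)$.

To get uniformity, notice that (\ref{e:cocycle}) and (\ref{e:words}) give $\int F_{2L} \, d\mu \leq 2 \int F_L \, d\mu$ for
invariant $\mu$. The continuous functions $\mu \mapsto 2^{-k} \int F_{2^k} \, d\mu$ therefore decrease to zero on the compact
set of $G$-invariant probability measures. By Dini's theorem, they do so uniformly. $\hfill\square$

\vs

We next transfer this to an arbitrary orbit of $b$.

\begin{lem} \label{l:typical}
For each $\varepsilon > 0$, the following holds for all large-enough $\ell$. For every $x \in M$, there exist $s \in I_\ell$ and a set
$E \subset I_\ell$ with $|E| \geq n^\ell/2$ such that
$$\rho(b^t,z) \leq 5 \varepsilon \ell \quad \mbox{ whenever } \quad t \in E \ \mbox{ and } \
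\dist \big( z,b^s(x) \big) < e^{-6\varepsilon\ell}.$$
\end{lem}

\noindent{\em Proof:} Let $L$ be given by Lemma \ref{l:exponents}. Choose $s$ and $t$ independently and uniformly in $I_\ell$,
and consider the random points
$$y_i := w_{0,i}(t) \big( b^s(x) \big) = a^{-i} \, b^{\, s + t_0 + \cdots + t_{i-1}n^{i-1}}(x), \qquad 0 \leq i \leq \ell.$$
Let $\nu_i$ be the law of $y_i$, and let $\mu_{\ell,x} := \frac{1}{\ell} \sum_{i<\ell} \nu_i$. Applying $b$ to $y_i$ amounts to
replacing $s$ by $s+n^i$, so $b_*\nu_i - \nu_i$ has total variation at most $2n^{i-\ell}$. Moreover,
$\nu_{i+1} = \frac1n \sum_\tau (g_\tau)_* \nu_i$. Therefore, both
$$b_* \mu_{\ell,x} - \mu_{\ell,x} \quad \mbox{ and } \quad
\frac1n \sum_\tau (a^{-1}b^\tau)_* \mu_{\ell,x} - \mu_{\ell,x}$$
have total variation at most $2/\ell$. It follows that every weak limit of measures $\mu_{\ell,x}$, with $\ell \to \infty$ and $x$
varying arbitrarily, is invariant under $b$, and then also under $a$. By compactness, if $\ell$ is large, then
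$\int F_L \, d\mu_{\ell,x} < \varepsilon L$ for all $x$.

The word $w_{i,i+L}(t)$ is independent of $y_i$. Hence, the nonnegative variable
$$S(s,t) := \frac1L \sum_{i=0}^{\ell-L} \rho \big( w_{i,i+L}(t), y_i \big)$$
has expectation at most $\frac{\ell}{L} \int F_L \, d\mu_{\ell,x} < \varepsilon\ell$. Fix $s$ for which its average over $t$ is at
most $\varepsilon \ell$. Then the set $E := \{ t : S(s,t) \leq 2\varepsilon\ell \}$ contains at least half of $I_\ell$.

Let $C := \max_\tau \rho(g_\tau)$. Choose $r_0 > 0$, independent of $\ell$, so that each of the functions
$\rho(a^{-L}b^u,\cdot)$, $u \in I_L$, varies by at most $\varepsilon L$ between points at distance $\leq r_0$.
We may assume that $e^{-2\varepsilon\ell} \leq r_0$, $2LC \leq \varepsilon\ell$ and $\rho(a^\ell) \leq \varepsilon\ell$.
Let $B$ be the open ball of center $y_0 = b^s(x)$ and radius $e^{-6\varepsilon\ell}$, and let $t \in E$. We claim that
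$$\rho(w_{0,k},z) \leq 4\varepsilon\ell \quad \mbox{ for all } z \in B \mbox{ and } 0 \leq k \leq \ell.$$
Assume this holds for all indices $i<k$. Then $\dist(w_{0,i}(z),y_i) \leq e^{-2\varepsilon\ell} \leq r_0$ for these indices and all
$z \in B$. For each residue class modulo $L$, cut $w_{0,k}$ into the blocks $w_{i,i+L}$ with $0 \leq i \leq k-L$ in this class, and at most
$2L$ remaining letters. Using (\ref{e:cocycle}) and averaging over the $L$ classes, we get
$$\rho(w_{0,k},z) \leq 2LC + \frac1L \sum_{i=0}^{k-L} \rho \big( w_{i,i+L}, w_{0,i}(z) \big)
\leq 2LC + S(s,t) + \varepsilon\ell \leq 4\varepsilon\ell.$$
This proves the claim by induction. Since $b^t = a^\ell w_{0,\ell}$, the lemma follows. $\hfill\square$

\subsection{All words have small derivatives}

We will use the bounded differences inequality \cite{McD}: if a function $\phi : I_\ell \to \R$ changes by at most 1 when a
single digit is changed, and $\bar\phi$ is its mean, then for $\lambda \geq 0$, each of the sets $\{\phi \geq \bar\phi + \lambda\}$ and
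$\{\phi \leq \bar\phi - \lambda\}$ has density at most $e^{-2\lambda^2/\ell}$ in $I_\ell$. The next consequence is well known.

\begin{lem} \label{l:concentration}
If $X,Y \subset I_\ell$ both have density at least $e^{-\theta\ell}$, then some element of $X$ differs from some element of $Y$ in at
most $\sqrt{2\theta} \, \ell$ digits.
\end{lem}

\noindent{\em Proof:} Let $\phi(t)$ be the least number of digits of $t$ to be changed to reach $X$. As $\phi$ vanishes on $X$, we have
$\bar\phi \leq \sqrt{\theta/2} \, \ell$. Similarly, $\min_Y \phi \leq \bar\phi + \sqrt{\theta/2} \, \ell$. $\hfill\square$

\vs

\noindent{\em Proof of the first assertion of Proposition \ref{p:slow}:} Fix $\gamma > 0$, and let $C_\gamma$ be such that
$\rho(a^k) \leq \gamma|k| + C_\gamma$ for all $k \in \Z$. Fix also $\varepsilon > 0$, and let $\ell$ be large. Given $x \in M$, let $s$ and $E$ be as
in Lemma \ref{l:typical}, and let $B$ be the open ball of center $y := b^s(x)$ and radius $e^{-6\varepsilon\ell}$.

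The manifold $M$ is covered by $O(e^{12d\varepsilon\ell})$ sets of diameter at most $e^{-12\varepsilon\ell}$. Hence there is a subset
$E' \subset E$, of density at least $e^{-13d\varepsilon\ell}$ in $I_\ell$, such that
$$\dist \big( b^t(y), b^{t'}(y) \big) \leq e^{-12\varepsilon\ell} \quad \mbox{ for all } t,t' \mbox{ in } E'.$$
For such $t,t'$, join $b^{t'}(y)$ to $b^t(y)$ by a path of length less than $e^{-11\varepsilon\ell}$, and pull it back by $b^{t'}$.
As long as the new path stays in $B$, lengths are multiplied by at most $e^{5\varepsilon\ell}$, so it cannot leave $B$. Thus
$z := b^{t-t'}(y)$ belongs to $B$. By (\ref{e:cocycle}), for all $t,t'$ in $E'$ and $t'' \in E$,
\begin{equation} \label{e:three}
\rho \big( b^{t''+t-t'}, y \big) \leq \rho(b^{t''},z) + \rho(b^{t'},z) + \rho(b^t,y) \leq 15 \varepsilon \ell.
\end{equation}

Now let $u$ be any integer with $|u| < n^\ell$, and fix $t' \in E'$. Apply Lemma \ref{l:concentration} to $E$ and the set of residues
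modulo $n^\ell$ of the integers $u+t'-t$, with $t \in E'$. As these integers have modulus less than $2n^\ell$, we obtain $t \in E'$ and
$t'' \in E$ such that
$$u = v + (t''+t-t'), \qquad v = v_1 n^{i_1} + \cdots + v_p n^{i_p},$$
where $0 \leq i_1 < \cdots < i_p \leq \ell$, the $v_j$'s are integers with $|v_j| \leq n$, and $p \leq \sqrt{26 d \varepsilon} \, \ell + 1$. From
$$b^v = a^{i_1} \, b^{v_1} \, a^{i_2-i_1} \, b^{v_2} \cdots a^{i_p-i_{p-1}} \, b^{v_p} \, a^{-i_p}$$
we get $\rho(b^v) \leq 2\gamma\ell + (p+1)(C_\gamma + n\rho(b))$. Together with (\ref{e:three}), this gives
$$\rho(b^u,y) \leq \Theta_\ell := 15\varepsilon\ell + 2\gamma\ell + \big( \sqrt{26d\varepsilon} \, \ell + 2 \big) \big( C_\gamma + n\rho(b) \big)
\quad \mbox{ for all } |u| < n^\ell.$$
Going back to $x$, for each $k \in I_\ell$ we obtain
$$\rho(b^k,x) \leq \rho(b^{k-s},y) + \rho(b^{-s},y) \leq 2\Theta_\ell.$$
Neither $\Theta_\ell$ nor the lower bound required on $\ell$ depends on $x$. Therefore,
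$$\limsup_{\ell \to \infty} \frac1\ell \max_{k \in I_\ell} \rho(b^k)
\leq 30\varepsilon + 4\gamma + 2\sqrt{26d\varepsilon} \, \big( C_\gamma + n\rho(b) \big).$$
Letting first $\varepsilon$ and then $\gamma$ go to zero, we conclude that $\rho(b^k) = o(\log k)$. $\hfill\square$

\subsection{Control of H\"older norms} \label{s:holder}

For $f \in \Diff^{1+\alpha}(M)$, view $Df(x)$ as an endomorphism of $\R^D$ that vanishes on the normal space at $x$. This respects the chain rule. We let
$$[f] := \sup_{x \neq y} \frac{\|Df(x) - Df(y)\|}{\dist(x,y)^\alpha}
\quad \mbox{ and } \quad \|f\| := e^{\rho(f)} + [f] + [f^{-1}].$$
Writing a difference of two products of matrices as a telescoping sum, we get
\begin{equation} \label{e:holder}
[f_p \cdots f_1] \leq \sum_{i=1}^p e^{\rho(f_p \cdots f_{i+1})} \, [f_i] \, e^{(1+\alpha)\rho(f_{i-1} \cdots f_1)}.
\end{equation}
In particular,
\begin{equation} \label{e:product}
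\|fg\| \leq 5 \, \|f\|^2 \, \|g\|^2.
\end{equation}

\noindent{\em End of the proof of Proposition \ref{p:slow}:} Assume $a$ and $b$ are of class $C^{1+\alpha}$. For $t \in I_\ell$, write
$b^t = a^\ell g_{t_{\ell-1}} \cdots g_{t_0}$ as a word of length $2\ell$ in the letters $a, g_0,\ldots,g_{n-1}$. By (\ref{e:words}), each
subword equals $a^j b^u$ for certain $|j| \leq \ell$ and $u \in I_\ell$. By what we have proved, $\rho(a^jb^u) = o(\ell)$ uniformly
in $j$ and $u$. Hence (\ref{e:holder}) yields $[b^t] \leq e^{o(\ell)}$, uniformly in $t \in I_\ell$. The same applies to $b^{-1}$,
which satisfies the same relation with $a$. Thus $b$ is slow. $\hfill\square$

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{On actions with a slow conjugating element}

In this section, we prove Proposition \ref{p:finite}. Thus, $a$ and $b$ are $C^{1+\alpha}$ diffeomorphisms,
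$aba^{-1}=b^n$, and $a$ is slow. By Proposition \ref{p:slow}, $b$ is slow as well. We fix an arbitrary
interior point $x$ of $M$, and we will show that it is periodic for $b$.

\subsection{Displacements near a point}

Denote by $B_r$ the closed ball of $\R^d$ of radius $r$ centered at the origin. Using a smooth chart, identify a neighborhood of
$x$ with $B_3$, so that $x=0$. From now on, we measure distances on $M$ with an auxiliary Riemannian metric that is Euclidean on
$B_3$, and we denote them by $|z-z'|$. This distance is the usual one on $B_1$, and it is bi-Lipschitz equivalent to
the one inherited from $\R^D$.

For an integer $N \geq 1$, let $\F_N$ be the set of products of at most five maps of the form $a^k$ or $b^k$, with $|k| \leq 2N$.
This set is symmetric, and $\max_{f \in \F_N} \|f\| = N^{o(1)}$ by (\ref{e:product}). Hence there are a nondecreasing
sequence $K_N \geq 1$ and a nonincreasing sequence $R_N \leq 1/4$, with
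$$K_N = N^{o(1)} \quad \mbox{ and } \quad 1/R_N = N^{o(1)},$$
such that every $f \in \F_N$ has the following properties:

\vspace{0.15cm}

\noindent (A) The map $f$ is $K_N$-Lipschitz on $M$. When $f$ is viewed as a map from $B_1$ into $\R^D$, its derivative is bounded by $K_N$
and is $\alpha$-H\"older with constant $K_N$.

\vspace{0.15cm}

\noindent (B) If $f(0) \in B_{1/2}$, then $f(B_{2R_N}) \subset B_1$, and in the chart we have
$\|Df(z) - Df(0)\| \leq 1/100$ for all $z \in B_{2R_N}$.

\vspace{0.15cm}

\noindent (Take for $K_N$ a large multiple of $\max_{\F_N} \|f\|$, and for $1/R_N$ a large fixed power of $K_N$.)
We write $K$ and $R$ when $N$ is understood. Below, ``$N$ large'' means larger than a constant that depends only on
$a$, $b$ and the choices just made.

We measure the {\em relative displacement} of a map $f$ on $B_r$ by
$$\Delta_r(f) := \frac1r \max_{z \in B_r} |f(z)-z|.$$
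The first item of the next lemma is a version, for long iterations, of Bonatti's estimate used in
\cite[\S 4.1]{BMNR}. The second says that a small relative displacement on a ball, however tiny this ball is,
propagates to $B_R$.

\begin{lem} \label{l:linear}
Let $0 < r \leq R$, and let $J \geq 1$ be an integer. Assume that $f,f^2,\ldots,f^J$ belong to $\F_N$ and that
$J \Delta_r(f) \leq 1/200$. Then:

\vspace{0.1cm}

\noindent {\em (i)} \ $0.9 \, J \, |f(z)-z| \leq |f^J(z)-z| \leq 1.1 \, J \, |f(z)-z|$ \ for all $z \in B_R$;

\vspace{0.1cm}

\noindent {\em (ii)} \ $\Delta_R(f) \leq 1/J$.
\end{lem}

\noindent{\em Proof:} Let $0 \leq j \leq J$. The map $f$ moves each point of $B_r$ by at most $r/(200J)$. Hence
$|f^j(z)-z| \leq r/200$ for all $z \in B_{r/2}$. In particular, (B) applies to $f^j$. For each vector $v$ of norm $r/2$, we get
$$\big| f^j(v) - f^j(0) - v \big| \leq \frac{|v|}{50} \quad \mbox{ and } \quad
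\big| f^j(v) - f^j(0) - Df^j(0)v \big| \leq \frac{|v|}{100}.$$
Thus $\|Df^j(0) - Id\| \leq 3/100$, and by (B) again, $\|Df^j - Id\| \leq 1/10$ on $B_{2R}$.

Let $z \in B_R$. We deduce that $|f^j(z)-z| \leq r/200 + R/10 \leq R/2$. In particular, the segment joining $z$ and $f(z)$ lies in
$B_{2R}$, hence
$$\Big| \big( f^{j+1}(z) - f^j(z) \big) - \big( f(z)-z \big) \Big| \leq \frac{|f(z)-z|}{10}.$$
Summing over $0 \leq j < J$ gives (i). Since $|f^J(z)-z| \leq R/2$, item (ii) follows from (i). $\hfill\square$

\subsection{Commutators that remain close to the identity}

For $k \geq 0$ and $m \geq 1$, let
$$b_k := a^k b a^{-k} = b^{n^k} \quad \mbox{ and } \quad u_{m,k} := b_{k+m} \, b_k^{-1} = b^{\, n^k(n^m-1)}.$$
All these maps commute, and for $t \in \Z$ and $m' \geq 1$ we have
\begin{align}
u_{m,k+1} &= a \, u_{m,k} \, a^{-1} = u_{m,k}^{\, n}, \label{e:expand}\\
u_{m,k}^{\, t} &= a^m \, b_k^{\, t} \, a^{-m} \, b_k^{-t} = a^{k+m} \, b^t \, a^{-m} \, b^{-t} \, a^{-k}, \label{e:commutator}\\
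u_{m,k+m'} &= u_{m,k} \; u_{m',k+m} \; u_{m',k}^{-1}. \label{e:periods}
\end{align}
In particular, $b_k^{\, t}$ and $u_{m,k}^{\, t}$ belong to $\F_N$ whenever $k,m \leq N$ and $|t| \leq 2N$. We fix the constants
$$\kappa := 2D(d+1) \quad \mbox{ and } \quad \sigma := \frac{\alpha}{24\kappa}.$$

\begin{lem} \label{l:pigeon}
For $N$ large, there exist integers $0 \leq i < i+m \leq \sqrt N$ such that each of the maps $f = a^m, a^{-m}, u_{m,i}$ satisfies
$\Delta_R(f) \leq N^{-3\sigma}$.
\end{lem}

\noindent{\em Proof:} Let $r := N^{-1/(6\kappa)}$, so that $r^\alpha = N^{-4\sigma}$, and $r \leq R$ for $N$ large. For $0 \leq i \leq \sqrt N$,
view $a^i$ and $b_i$ as maps from $B_1$ into $\R^D$. By (A), their values and derivatives at the origin form a point of a ball of radius
$O(K)$ in $\R^\kappa$. This ball is covered by $O(K^\kappa r^{-2\kappa}) = N^{1/3+o(1)}$ sets of diameter $r^2$. As there are more than
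$\sqrt N$ indices, two of them, say $i<j$, give points at distance at most $r^2$. Using (A) and Taylor's formula, we obtain for all $z \in B_r$,
$$|a^j(z) - a^i(z)| \leq N^{o(1)} r^{1+\alpha} \quad \mbox{ and } \quad |b_j(z) - b_i(z)| \leq N^{o(1)} r^{1+\alpha}.$$
Let $m := j-i$. Applying the $K$-Lipschitz maps $a^{-i}$, $a^{-j}$ and $b_i^{-1}$, we get $\Delta_r(f) \leq N^{-4\sigma+o(1)}$ for each of
the three maps $f$ of the statement. Their first $J := \lceil N^{3\sigma} \rceil$ powers belong to $\F_N$, because $mJ \leq 2N$. We conclude by
Lemma \ref{l:linear} (ii). $\hfill\square$

\vs

The next lemma is the heart of the proof. By Lemma \ref{l:linear}, taking a moderate power $u_{m,k}^{\, t}$ cannot substantially reduce
a small displacement. However, by (\ref{e:commutator}), this power is about as close to the identity as $a^m$ is, provided $t$ is a return time of $b_k$.

\begin{lem} \label{l:gap}
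The following holds for $N$ large. Assume that $1 \leq m \leq \sqrt N$ and $\Delta_R(a^{\pm m}) \leq N^{-3\sigma}$. Then for all $0 \leq k \leq N$,
$$\Delta_R(u_{m,k}) \leq N^{-\sigma} \quad \implies \quad \Delta_R(u_{m,k}) \leq N^{-2\sigma}.$$
\end{lem}

\noindent{\em Proof:} Write $u := u_{m,k}$, and let $r := R/(4K)$. The manifold $M$ is covered by $Q = N^{o(1)}$ sets of diameter at most $r$.
Two of the points $b_k^{-j}(0)$, $0 \leq j \leq Q$, lie in the same set. Applying a power of $b_k$ and using (A), we find
$1 \leq t \leq Q$ such that $b_k^{-t}(0) \in B_{R/4}$.

Let $z \in B_r$. By (A), the point $z' := b_k^{-t}(z)$ lies in $B_{R/2}$, so $|a^{-m}(z') - z'| \leq RN^{-3\sigma}$. By (A) again,
the point $z'' := b_k^{\, t} a^{-m}(z')$ satisfies $|z''-z| \leq KRN^{-3\sigma}$. In particular, $z'' \in B_R$. By (\ref{e:commutator}), we have
$u^t(z) = a^m(z'')$, and therefore
$$|u^t(z) - z| \leq |a^m(z'') - z''| + |z''-z| \leq 2KRN^{-3\sigma}.$$
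On the other hand, $t \Delta_R(u) \leq QN^{-\sigma} \leq 1/200$. Hence Lemma \ref{l:linear} (i), applied with radius $R$ and $J=t$, gives
$|u(z)-z| \leq 3KRN^{-3\sigma}$. As this holds for all $z \in B_r$, we have
$$\Delta_r(u) \leq 12 K^2 N^{-3\sigma} = N^{-3\sigma+o(1)}.$$
We conclude by Lemma \ref{l:linear} (ii), applied with radius $r$ and $J = \lceil N^{2\sigma} \rceil$. $\hfill\square$

\begin{defi}
An integer $m$ is an {\em $N$-period} if $1 \leq m \leq \sqrt N$ and
$$\Delta_{R_N}(u_{m,k}) \leq N^{-\sigma} \quad \mbox{ for all } \sqrt N \leq k \leq N.$$
\end{defi}

\begin{lem} \label{l:period}
For $N$ large, there exists an $N$-period. Moreover, for every $N$-period $m$ and all $z \in B_{R_N}$,
\begin{equation} \label{e:growth}
|u_{m,k+1}(z) - z| \geq 1.8 \, |u_{m,k}(z) - z| \quad \mbox{ for } \sqrt N \leq k < N,
\end{equation}
and
\begin{equation} \label{e:decay}
|u_{m,k}(z) - z| \leq (1.8)^{k-N} \quad \mbox{ for } \sqrt N \leq k \leq N.
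\end{equation}
\end{lem}

\noindent{\em Proof:} Let $i$ and $m$ be given by Lemma \ref{l:pigeon}. The inequality $\Delta_R(u_{m,k}) \leq N^{-\sigma}$ holds for $k=i$.
If it holds for some $k<N$, then $\Delta_R(u_{m,k}) \leq N^{-2\sigma}$ by Lemma \ref{l:gap}. By (\ref{e:expand}) and
Lemma \ref{l:linear} (i) with $J=n$,
$$\Delta_R(u_{m,k+1}) \leq 1.1 \, n \, N^{-2\sigma} \leq N^{-\sigma}.$$
By induction, $m$ is an $N$-period.

For any $N$-period $m$, the lower bound in Lemma \ref{l:linear} (i), with $J=n \geq 2$, gives (\ref{e:growth}). Since
$|u_{m,N}(z) - z| \leq 1$, this implies (\ref{e:decay}). $\hfill\square$

\subsection{All points are periodic}

So far, the integer $m$ depends on $N$. The exponential estimate (\ref{e:decay}) allows us to remove this dependence.

\begin{lem} \label{l:scales}
For $N$ large, every $N$-period is also a $2N$-period.
\end{lem}

\noindent{\em Proof:} Let $m$ be an $N$-period. By Lemma \ref{l:period}, there is a $4N$-period $m' \leq 2\sqrt N$. Let
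$R' := R_{4N}$, which is at most $R_{2N} \leq R_N$. By (\ref{e:decay}), each of the maps
\begin{equation} \label{e:list}
u_{m,k} \quad \big( \sqrt N \leq k \leq N/2 \big) \qquad \mbox{ and } \qquad u_{m',k} \quad \big( 2\sqrt N \leq k \leq 3N \big)
\end{equation}
moves the points of $B_{R'}$ by at most $(1.8)^{-N/2}$. If $u$ is one of these maps, then $u^{-1} \in \F_{4N}$, hence
$|u^{-1}(z) - z| \leq K_{4N} |z - u(z)|$. Thus, these maps and their inverses move the points of $B_{R'}$ by at most
$$\delta := K_{4N} \, (1.8)^{-N/2}.$$

Let $\sqrt{2N} \leq k \leq 2N$. We claim that $u_{m,k}$ is a product of at most $4N$ maps of the list (\ref{e:list}) and their inverses.
This is clear for $k \leq N/2$. Otherwise, write $k = k_0 + pm'$, with $N/2 - m' < k_0 \leq N/2$ and $p < 2N$. For $N$ large, $k_0 \geq 2\sqrt N$.
Repeated use of (\ref{e:periods}) gives
$$u_{m,k} = u_{m,k_0} \prod_{j=0}^{p-1} u_{m',k_0+jm'+m} \; u_{m',k_0+jm'}^{-1},$$
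which proves the claim.

For $N$ large, we have $4N\delta < R'/2$. Hence, when the factors are applied successively to a point of $B_{R'/2}$, this point never leaves $B_{R'}$, and
$$\Delta_{R'/2}(u_{m,k}) \leq \frac{8N\delta}{R'}.$$
The right-hand side is exponentially small in $N$. We may therefore apply Lemma \ref{l:linear} (ii) with $2N$ in place of $N$, radius
$R'/2$, and $J = \lceil (2N)^\sigma \rceil$. This yields $\Delta_{R_{2N}}(u_{m,k}) \leq (2N)^{-\sigma}$. $\hfill\square$

\vs

\noindent{\em Proof of Proposition \ref{p:finite}:} Fix a large $N_0$ and an $N_0$-period $m$. By Lemma \ref{l:scales}, $m$ is an
$N$-period for each $N$ of the form $2^p N_0$. The corresponding intervals $[\sqrt N, N)$ cover $[\sqrt{N_0},\infty)$. Therefore,
(\ref{e:growth}) gives
$$|u_{m,k+1}(x) - x| \geq 1.8 \, |u_{m,k}(x) - x| \quad \mbox{ for all } k \geq \sqrt{N_0}.$$
As $M$ has finite diameter, all these displacements vanish. Since $u_{m,k}$ is a positive power of $b$, the point $x$ is periodic for $b$.

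We have shown that every interior point of $M$ is periodic for $b$. A theorem of Montgomery \cite{Mon} states that a homeomorphism of a
connected manifold without boundary, all of whose points are periodic, has finite order. Applying it to the interior of $M$, we conclude
that a positive power of $b$ is the identity there, hence on $M$. $\hfill\square$

\vs

This completes the proof of Theorem \ref{t:main}, and with it those of Theorems \ref{t:higman}, \ref{t:BG} and \ref{t:solvable}.

\end{document}
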